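\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\AAA}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
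\newcommand{\UU}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\uu}{\mathrm u}
\newcommand{\st}{\mathrm s}
\newcommand{\inn}{\mathrm{in}}

\title{Breakdown of all resonant tori in the Trojan region\\ of the Restricted 3-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Restricted Planar Circular 3-Body Problem, a massless asteroid moves in the plane of two primaries which revolve on circles. When the mass ratio $\mu$ is small, the Trojan asteroids, which librate around the Lagrange point $L_4$, form a nearly integrable system with many KAM tori. Since Poincar\'e one expects that no resonant torus survives, but for a given $\mu$ perturbation theory only reaches finitely many resonances. We prove that all of them break. The result holds for every sufficiently small $\mu$, in an open region of librations with eccentricity of order $\mu^{1/3}$. In this region no invariant torus surrounding the libration center has rational rotation number, these tori are nowhere dense, and between any two of them there is a horseshoe. The proof shows that the non-vanishing of one Stokes constant controls the resonances of all orders. It is not computer assisted.
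\end{abstract}

\tableofcontents

\section{Introduction and main result}\label{sec:intro}

The Restricted Planar Circular 3-Body Problem (RPC3BP) describes an asteroid of zero mass attracted by a star and a planet, which move on circular orbits in the plane of the asteroid. We give the star mass $1-\mu$ and the planet mass $\mu$, and use a rotating heliocentric frame in which they rest at $(0,0)$ and $(1,0)$. The Hamiltonian is
\[
H=\frac{|p|^2}{2}-(q_1p_2-q_2p_1)-\frac1{|q|}-\mu\,\UU(q),
\qquad
\UU(q)=\frac1{|q-(1,0)|}-\frac1{|q|}-q_1 .
\]

For small $\mu$, the invariant manifolds of the Lagrange point $L_3$ follow two loops, one around each of the triangular points $L_4$ and $L_5$. Baldom\'a, Giralt and Guardia \cite{BGG22,BGG23} gave an exponentially small formula for the splitting of these manifolds. Its leading coefficient is a Stokes constant, whose non-vanishing is the subject of their computer assisted work with Capi\'nski \cite{BCGG25}. Chaotic motions near the two loops were then constructed in \cite{BGG23b}.

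The loops enclose the Trojan, or tadpole, orbits. To all orders of averaging these orbits fill invariant tori, and a dense set of the tori is resonant. The picture inherited from Poincar\'e \cite{Poi92} and KAM theory is that each resonant torus is replaced by a chaotic zone. Perturbation methods test this for one resonance at a time, under a smallness condition on $\mu$ which depends on the resonance. They do not decide what happens to all the resonances of one given system.

For the RPC3BP one knows the splitting of particular separatrices (see also \cite{Xia92,GMS16}) and the absence of meromorphic integrals \cite{Yag24}. Statements about all resonances are known for generic systems, as in \cite{Zeh73}. In analytic families, a curve of periodic points with given rotation number exists either for all parameters or for a discrete set of them \cite{AMS23,FS24}. Finally, entire maps have no saddle connections \cite{Ush80}, a fact applied to the standard map in \cite{VT91}. The last argument does not apply to the RPC3BP, whose complex solutions run into collisions.

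The purpose of this paper is to prove the expected picture in the Trojan region. We use the osculating elements of the Hamiltonian with $\mu=0$. Let $L$ be the square root of the semimajor axis, $\lambda$ the mean longitude and $-\vt$ the longitude of the perihelion, with both angles measured from the planet. Put $L=1-\sqrt\mu\,\Lambda$. In the slow time $\sqrt\mu\,t$, the librations are governed at first order by
\begin{equation}\label{def:averaged}
\EE(\lambda,\Lambda)=\frac32\Lambda^2+V(\lambda),
\qquad
V(\lambda)=\frac1{2\sin(\lambda/2)}+2\sin^2(\lambda/2).
\end{equation}
The triangular point is $\lambda=\pi/3$, where $V=3/2$, and $L_3$ is $\lambda=\pi$, where $V=5/2$. The tadpole orbits are those with $3/2<\EE<5/2$.

Fix $3/2<E_1<E_2<5/2$ and consider the energy level
\begin{equation}\label{def:level}
H=-\frac32+\mu^{2/3}j,\qquad j>0 .
\end{equation}
On this level the Trojan orbits have eccentricity close to $\sqrt{2j}\,\mu^{1/3}$. Inside it we take the section
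\[
\AAA=\{L=1,\ \pi/3<\lambda<\pi,\ E_1\le V(\lambda)\le E_2\},
\]
which is an annulus with coordinates $(\lambda,\vt)$. For small $\mu$, following the flow during one libration defines a Poincar\'e map $\PP$ near $\AAA$. By an \emph{invariant curve} we always mean a homotopically non-trivial Jordan curve which is mapped onto itself. Its orbits fill an invariant torus, called \emph{resonant} if the rotation number of the curve is rational. This includes tori filled with periodic orbits and tori made of unsplit separatrices.

\begin{theorem}\label{thm:main}
There is a set $\ZZ\subset(0,\infty)$, with finitely many points in each bounded interval, which has the following property. For every compact $\KK\subset(0,\infty)\setminus\ZZ$ and all $3/2<E_1<E_2<5/2$ there is $\mu_0>0$ such that, for every $\mu\in(0,\mu_0)$ and every $j\in\KK$, the map $\PP$ has no invariant curve in $\AAA$ with rational rotation number.
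\end{theorem}

The threshold $\mu_0$ does not depend on the resonance, and no value of $\mu<\mu_0$ is excluded. To our knowledge, no such statement was available in any open region of the 3-Body Problem. Invariant curves with Diophantine rotation number do exist (see Section~\ref{sec:strategy}), and the theorem describes what lies between them.

\begin{corollary}\label{cor:main}
Let $\mu$ and $j$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The union of the invariant curves is nowhere dense in $\AAA$.
\item Between any two invariant curves there is a hyperbolic periodic orbit with a transverse homoclinic point. In particular, a torus accumulated by other invariant tori is accumulated by horseshoes.
\item Every real-analytic first integral defined on the part of the energy level between two of these tori is constant.
\end{enumerate}
\end{corollary}

\begin{remark}
The constant $\mu_0$ is not explicit, and we do not know whether $\ZZ$ is empty. The theorem does not reach the center of the librations, the separatrix, or the secondary tori inside resonant islands. By symmetry it also holds around the other triangular point.
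\end{remark}

\begin{remark}
Our Stokes constant plays the same role as the one in \cite{BCGG25}. We derive our own inner equation and prove the non-vanishing by hand, so the results of \cite{BGG22,BGG23,BCGG25} are not used.
\end{remark}

Section~\ref{sec:inner} introduces the inner equation. Section~\ref{sec:strategy} reduces the main result to three theorems. After the preparations of Section~\ref{sec:HJ}, these are proved in Sections~\ref{sec:stokes}, \ref{sec:return} and~\ref{sec:twist}. A local lemma on periodic points is proved in Appendix~\ref{app:ends}.

\section{The tadpole orbits and the inner equation}\label{sec:inner}

The proof has the following steps.
\begin{enumerate}[label=\Alph*.]
\item We continue the averaged tadpole orbits to complex time. They meet one collision with the planet per period in each half plane.
\item Near the collision the system tends to Hill's problem. We attach a Stokes constant to each of its energy levels and show that it vanishes only on a discrete set.
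\item When the constant is not zero, $\PP$ is close to a variant of the standard map. This holds on a complex domain which extends well beyond the place where the kick has size one.
\item A map of this kind has no invariant curve with rational rotation number.
\end{enumerate}
Steps A to C follow Lazutkin's approach to exponentially small splitting \cite{Laz84,Gel99}, in the Hamilton--Jacobi form of \cite{Sau01,Bal06}. The role of the complex collision was found, for the separatrix of $L_3$, in \cite{BGG22}. The use of Hill's problem for coorbital encounters goes back to \cite{HP86}, and that of the standard map as a local model to \cite{Chi79}.

Let $\delta=\mu^{1/3}$. Define $J$ so that $L-\delta^2J$ is the angular momentum, and put
\[
\lambda=\delta y,\qquad L=1-\delta v,\qquad X=\sqrt J e^{i\vt},\qquad Y=\sqrt J e^{-i\vt}.
\]
With the symplectic form $dy\wedge dv+dJ\wedge d\vt$, the Hamiltonian becomes
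\begin{equation}\label{def:scaled}
\HH=\delta^{-2}\Big(H+\frac32\Big)=XY-\frac32v^2+\OO(\delta v^3)-\delta\,\UU ,
\end{equation}
and the level \eqref{def:level} is $\HH=j$. The equations of motion are $\dot y=-\HH_v$, $\dot v=\HH_y$, $\dot X=i\HH_Y$, $\dot Y=-i\HH_X$, where subscripts denote derivatives. The first order expansion of Kepler motion in the eccentricity shows that, as $\delta\to0$, $\HH$ tends to $XY-\frac32v^2-1/r$, with
\[
r^2=x_1^2+x_2^2,\qquad x_1=-2v-\frac{X+Y}{\sqrt2},\qquad x_2=y-i\sqrt2\,(X-Y).
\]
The limit equations are those of Hill,
\begin{equation}\label{eq:hill}
\ddot x_1-2\dot x_2-3x_1=-\frac{x_1}{r^3},\qquad \ddot x_2+2\dot x_1=-\frac{x_2}{r^3}.
\end{equation}

The zero energy orbit of $\frac32v^2+1/y$ is $y_0(z)=(27/2)^{1/3}(iz)^{2/3}$, taken positive on the negative imaginary axis. The symplectic change $y=y_0(z)$, $v=y_0'(z)/3+W/y_0'(z)$ turns the limit Hamiltonian into
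\begin{equation}\label{def:Nin}
XY-W-N_\inn(z,W,X,Y),\qquad N_\inn=-\frac14y_0W^2+\Big(\frac1r-\frac1{y_0}\Big),
\end{equation}
where $r$ is the root close to $y_0$. The graph $W=S_z$, $J=j-S_\vt$ lies in the level $j$ when $S(z,\vt)$ solves the \emph{inner equation}
\begin{equation}\label{eq:inner}
S_z+S_\vt+N_\inn\big(z,S_z,\sqrt Je^{i\vt},\sqrt Je^{-i\vt}\big)=0,\qquad J=j-S_\vt .
\end{equation}
For $\beta\in(0,1/10)$ and large $\kappa$, consider the half planes
\[
\DD^\uu=\{\Im z<-\kappa-\beta\Re z\},\qquad \DD^\st=\{\Im z<-\kappa+\beta\Re z\}.
\]
A \emph{pair of inner solutions} consists of solutions $S^\uu,S^\st$ of \eqref{eq:inner} which are holomorphic on $\DD^{\uu,\st}\times\{|\Im\vt|<1\}$, are $2\pi$-periodic in $\vt$, and have gradient $\OO(|z|^{-4/3})$.

\section{Strategy of the proof}\label{sec:strategy}

At $z=-id$, the gradient of $S^\uu-S^\st$ is, at first order, a Stokes constant times a factor of size $e^{-d(1+o(1))}$. The first theorem says that this constant is not zero.

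\begin{theorem}\label{thm:stokes}
There is a set $\ZZ\subset(0,\infty)$, with finitely many points in each bounded interval, such that for positive $j\notin\ZZ$ no pair of inner solutions satisfies
\begin{equation}\label{eq:toosmall}
\sup_{|\Im\vt|\le1/2}\big|\nabla(S^\uu-S^\st)(-id,\vt)\big|=\OO(e^{-3d/2})\qquad\text{as }d\to\infty .
\end{equation}
\end{theorem}

To state the second one, consider real-analytic exact area preserving maps
\[
\FF(\ph,I)=\big(\ph+\omega(I)+g(\ph,I),\ I+f(\ph,I)\big),
\]
with $f,g$ $2\pi$-periodic in $\ph$. We call $\FF$ \emph{$(B,R,\eps)$-standard} if there are $b\in[-B,B]$ and $K\in(0,\eps^2]$ such that $\omega,f,g$ are real on the reals, holomorphic on
\[
\{(\ph,I)\in\C^2:\ |I|<R,\ Ke^{|\Im\ph|}<R\},
\]
and satisfy there
\begin{equation}\label{def:standard}
\begin{gathered}
|\omega(I)-I|+|\omega'(I)-1|\le\eps,\\
\big|f-Ke^{-bI}\sin\ph\big|+\big|g-Ke^{-bI}(\sin\ph-b\cos\ph)\big|\le\eps Ke^{|\Im\ph|}.
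\end{gathered}
\end{equation}
For $b=0$ the model is the standard map.

\begin{theorem}\label{thm:return}
Let $\KK,E_1,E_2$ be as in Theorem~\ref{thm:main}, with the set $\ZZ$ of Theorem~\ref{thm:stokes}. There is $B>0$ such that, given $R>10$ and $\eps>0$, the following holds for all small $\mu$ and all $j\in\KK$. Every point of $\AAA$ has an annular neighborhood in the section, with analytic coordinates $(\ph,I)$, in which the point satisfies $|I|\le\pi$ and $\PP$ is $(B,R,\eps)$-standard.
\end{theorem}

\begin{theorem}\label{thm:twist}
For every $B>0$ there are $R>10$ and $\eps_0>0$ such that, for $\eps\le\eps_0$, no $(B,R,\eps)$-standard map has an invariant curve in $\{|I|\le2\pi\}$ with rational rotation number.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Take $B$ from Theorem~\ref{thm:return}, then $R$ and a small $\eps$ from Theorem~\ref{thm:twist}. Let $\Gamma\subset\AAA$ be an invariant curve and apply Theorem~\ref{thm:return} at one of its points. By Moser's twist theorem \cite{Mos73}, each of the annuli $\pi<\pm I<2\pi$ contains an invariant curve on which $\PP$ is minimal. If $\Gamma$ met one of them it would contain it, and so be equal to it, which is impossible. Hence $\Gamma\subset\{|I|<2\pi\}$, and its rotation number is irrational by Theorem~\ref{thm:twist}.

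For the corollary we use three classical facts on twist maps \cite{KH95}. The invariant curves in a compact annulus form a compact family of Lipschitz graphs. The rotation number is continuous on this family. There is at most one curve for each irrational rotation number.

It follows that two different invariant curves are disjoint. The closed annulus between them contains two invariant curves which lie in the same chart, with different rotation numbers. Since the rationals in between are omitted, it contains a Birkhoff region of instability. This is an annulus bounded by two invariant curves, with no other one inside. It meets every vertical segment joining the two original curves in the chart, which proves the first item.

The restriction of a twist map to a region of instability has positive topological entropy \cite{Boy88,Ang90}. Katok's theorem \cite{Kat80} then gives the second item. An analytic invariant function is constant near a hyperbolic point with a transverse homoclinic orbit \cite{Mos73}, which gives the third.
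\end{proof}

\section{The Hamilton--Jacobi equation along a tadpole orbit}\label{sec:HJ}

All estimates in this section are uniform for $E\in[E_1,E_2]$ and $j\in\KK$. We write $a\asymp b$ when $a/b$ lies between two positive constants.

\subsection{The complex singularities and the twist}

Let $Z_0(t)=(\lambda_0(t),\Lambda_0(t))$ be the solution of $\dot\lambda=3\Lambda$, $\dot\Lambda=-V'(\lambda)$ with energy $E$, with $0<\lambda_0<\pi$, and with $\lambda_0$ minimal at $t=0$. Let $T_0(E)$ be its period.

\begin{lemma}\label{lem:tadpole}
There are $0<\sigma<\sigma'$, continuous in $E$, such that $Z_0$ is holomorphic and $0<\Re\lambda_0<\pi$ on the strip $|\Im t|<\sigma'$ minus the slits $\{\Re t\in T_0\Z,\ |\Im t|\ge\sigma\}$. Moreover $\lambda_0(t)=y_0(t-i\sigma)(1+o(1))$ as $t\to i\sigma$, and $T_0'(E)>0$.
\end{lemma}

\begin{proof}
The function $s=\sin(\lambda_0/2)$ satisfies
\[
\dot s^2=\frac{3(1-s^2)\Pi(s)}{4s},\qquad \Pi(s)=2Es-4s^3-1 .
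\]
The signs of $\Pi$ at $-1,0,\frac12,1$ show that its roots satisfy $s_3<-1<0<s_1<s_2<1$. Thus $t(s)$ is a Schwarz--Christoffel map of the upper half plane, regular at infinity. Its angles are $\pi/2$ at $s_3,-1,s_1,s_2,1$ and $3\pi/2$ at $0$. The image is an L-shaped hexagon with
\[
t(s_1)=0,\quad t(s_2)=T_0/2,\quad t(1)=T_0/2+i\sigma',\quad t(0)=i\sigma,\qquad \sigma<\sigma' .
\]
It contains the rectangle $0<\Re t<T_0/2$, $0<\Im t<\sigma'$. By reflection, $s(t)$ extends to the slit strip and omits $(-\infty,0]\cup[1,\infty)$ there. This gives the first claim. The second follows from $\dot\lambda_0^2\sim-6/\lambda_0$ near $s=0$.

By Chicone's criterion \cite{Chi87}, $T_0'>0$ if $(V-3/2)/V'^2$ has positive second derivative in $\lambda$. Put $a=4s^2+2s+1$ and $m=8s^3-4s^2+3$. This quotient equals $8s^3/(a^2(1-s))$, and its $\lambda$-derivative is the positive function $4s^2m\sqrt{1-s^2}/(a^3(1-s)^2)$. Since $3a'/a\le4\sqrt3$, the logarithmic $s$-derivative of the latter is at least
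\[
\frac2s+\frac3{2(1-s)}+\frac{m'}m-4\sqrt3 .
\]
For $s\ge1/3$ we have $m'\ge0$, and the first two terms add up to at least $7/2+2\sqrt3>4\sqrt3$. For $s\le1/3$ they add up to at least $15/2$, while $m'/m\ge-1/4$. So the expression is positive.
\end{proof}

Fix $\beta\in(0,1/10)$ with $\beta T_0<\min(\sigma,\sigma'-\sigma)$. In the fast time $\tau=\delta^{-3/2}t$, put $A=\delta^{-3/2}\sigma$, $T=\delta^{-3/2}T_0$ and
\[
\DD=\big\{|\Im\tau|<A-\kappa+\beta\min(\Re\tau,T-\Re\tau),\ -T/4<\Re\tau<5T/4\big\}.
\]
Its overlap with its translate is
\[
\DD'=\DD\cap(\DD-T)=\{|\Im\tau|<A-\kappa-\beta|\Re\tau|,\ |\Re\tau|<T/4\}.
\]
Let $d(\tau)$ be the distance to the four points $\pm iA$, $T\pm iA$. On $\DD$ we have $\kappa/2\le d\le C\delta^{-3/2}$ and $|\lambda_0|\asymp|s|\asymp\delta d^{2/3}$.

\subsection{Coordinates along the orbit}

The polynomials $s(8s^3-1)$ and $\Pi$ have no common root. Choose real polynomials $P_1,P_2$, continuous in $E$, with $P_1(0)=0$ and $P_1\cdot(8s^3-1)+2P_2\Pi=1$. The vector
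\[
n(t)=2s\,\big(2P_1(s)\tan(\lambda_0/2),\ P_2(s)\Lambda_0\big)=\big(\OO(s^3),\OO(s^{1/2})\big)
\]
satisfies $\det(\dot Z_0,n)=d\EE(n)=1$ and $\det(\dot n,n)=\OO(s^2)$. Hence
\[
(\lambda,\Lambda)=Z_0(t)+\nu\,n(t),\qquad w=\nu+\tfrac12\det(\dot n,n)\,\nu^2
\]
define symplectic coordinates $(t,w)$, $T_0$-periodic in $t$, for $|w|\le c/|s|$ with $c$ small. On this disc $\EE=\OO(1/s)$. By Cauchy's estimate, $\EE=E+w+Q_0(t,w)$ with $Q_0=\OO(sw^2)$. Along the real orbit, the section $\{L=1,\ \lambda>\pi/3\}$ is $t=T_0/2$.

With $W=\delta w$ we have $dy\wedge dv=d\tau\wedge dW$, and \eqref{def:scaled} reads
\[
\HH=J-\delta(E-2)-W-N,\qquad N=Q(\tau,W)+F(\tau,W,\vt,J).
\]
Here $Q=\delta Q_0(\delta^{3/2}\tau,W/\delta)$ and $F=\delta(\UU-V+2)+\OO(\delta v^3)$.

The function $\UU$ is holomorphic and $\OO(1/\lambda)$ when $|\delta v|,|\delta X|,|\delta Y|\le c|\lambda|$. It equals $V-2$ at $v=X=Y=0$. So $\UU-V+2=\OO(\delta/\lambda^2)$ for bounded $v,X,Y$ and large $\kappa$. Also $v=\OO(d^{-1/3})$ and $\delta=\OO(d^{-2/3})$. Therefore, with $\varrho=1$,
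\begin{equation}\label{eq:hyp}
\begin{gathered}
|Q|\le Cd^{2/3}|W|^2,\qquad |F|\le Cd^{-4/3}\\
\text{for}\quad |W|<cd^{-2/3},\quad |J-j|<c,\quad |\Im\vt|<\varrho+1 .
\end{gathered}
\end{equation}
Finally, $n=(\OO(s^3),(1+o(1))/(3\Lambda_0))$ as $s\to0$. So, if $z=\tau-iA$ or $z=\tau-T-iA$ stays bounded and $\delta\to0$, these coordinates tend to those of \eqref{def:Nin}, and $N\to N_\inn$.

\subsection{The fixed point equation and the functional setting}

We treat together the domains $\DD,\DD'$, with the weight $d$ above, and the domains $\DD^\uu$, $\DD^\st$, $\DD^\uu\cap\DD^\st$, with $d=|z|$. Each is convex and has a top end and a bottom end, which are vertices or directions at infinity. Every point is joined to both ends, inside the domain, by segments or rays of slope at least $\beta$ in modulus. For $g=\sum g_k(\tau)e^{ik\vt}$ put
\[
\|g\|_\alpha=\sum_{k\in\Z}e^{\varrho|k|}\sup_\tau d^\alpha|g_k|,\qquad\text{so that}\qquad \|gh\|_{\alpha+\alpha'}\le\|g\|_\alpha\|h\|_{\alpha'} .
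\]
Define the operator
\[
(\GG g)_k(\tau)=\int^\tau e^{ik(\tau'-\tau)}g_k(\tau')\,d\tau' .
\]
The integral starts at the top end if $k>0$ and at the bottom end if $k<0$. If $k=0$ it starts at a fixed point, which is $T/2$ for $\DD$. Then $(\partial_\tau+\partial_\vt)\GG g=g$.

For $k\ne0$ the exponential is at most $e^{-\beta|k||\tau'-\tau|/2}$. Also, $d(\tau)$ and $d(\tau')$ differ by a factor at most $1+|\tau'-\tau|$. Hence
\begin{equation}\label{eq:G}
\|\partial_\vt\GG g\|_\alpha+\|\partial_\tau\GG g\|_\alpha\le C(\beta)\|g\|_\alpha,\qquad |\alpha|\le2 .
\end{equation}

\begin{proposition}\label{prop:HJ}
Assume \eqref{eq:hyp}, let $\eta$ be a constant with $\|\eta\|_{4/3}\le r_0$, and consider
\begin{equation}\label{eq:HJ}
S_\tau+S_\vt+N(\tau,S_\tau,\vt,j+\eta-S_\vt)=\eta .
\end{equation}
The following holds if $\kappa$ is large in terms of $r_0$ and the other constants.
\begin{enumerate}
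\item There is a solution $S=\GG g$ with $\|g-\eta\|_{4/3}\le C_0$, where $C_0$ does not depend on $r_0$. It is holomorphic in $\eta$ and $j$. The function $g$ is unique in any prescribed ball of $\|\cdot\|_{4/3}$.
\item Let $S^1,S^2$ be solutions whose gradients are bounded by a given constant in $\|\cdot\|_{4/3}$. Suppose that the domain contains the $30$-neighborhood of a vertical segment or ray $\JJ$. Then, near $\JJ$,
\[
S^1-S^2=\Upsilon\circ u,\qquad \nabla u=(1,-1)+\OO(d^{-2/3}).
\]
The function $\Upsilon$ is holomorphic and $2\pi$-periodic on the horizontal strip swept by $u(\JJ,0)$, and $|\Upsilon'|\le C$. Both $u$ and $\Upsilon$ inherit holomorphic dependence on parameters.
\end{enumerate}
\end{proposition}

\begin{proof}
We solve $g=\eta-N(\tau,\partial_\tau\GG g,\vt,j+\eta-\partial_\vt\GG g)$. Expand $N$ in powers of $W$ and $J-j$, and use \eqref{eq:hyp}, Cauchy's estimates and \eqref{eq:G}. On any ball of $\|\cdot\|_{4/3}$ and for large $\kappa$, we get $\|F\|_{4/3}\le C_0/2$, with $C_0$ independent of the ball. We also get that $\|Q\|_2$, $\|N_W\|_{2/3}$ and $\|N_J\|_{4/3}$ are bounded. So the right hand side takes values within $C_0$ of $\eta$ and has Lipschitz constant $\OO(\kappa^{-2/3})$. This proves the first item.

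Subtracting the two equations, $D=S^1-S^2$ satisfies $D_\vt+(1+a)D_\tau=0$ with $\|a\|_{2/3}\le C$. The function $u=\tau-\vt+\GG h$ solves the same equation if $h=-a(1+\partial_\tau\GG h)$, which is a contraction in $\|\cdot\|_{2/3}$.

For large $\kappa$ we have $|u_\tau-1|<1/10$. Hence $u(\cdot,0)$ is univalent, and its image contains the band $u(\JJ,0)+(-20,20)$. Define $\Upsilon$ by $D(\tau,0)=\Upsilon(u(\tau,0))$. Both $D$ and $u$ are constant along the curves $d\tau/d\vt=1+a$, while $D$ and $u+\vt$ are periodic in $\vt$. Following these curves from $\vt=0$ to $\vt=2\pi$ shows that $\Upsilon$ is periodic and that $D=\Upsilon\circ u$. Finally $\Upsilon'=D_\tau/u_\tau$ is bounded.
\end{proof}

\section{Nonvanishing of the Stokes constant}\label{sec:stokes}

In this section we prove Theorem~\ref{thm:stokes}.

\subsection{Analytic dependence on the energy}

Equation \eqref{eq:inner} is singular at $j=0$. To remove the singularity we use another angle conjugate to $J$, given by
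\[
X=e^{i\wt\vt},\qquad Y=Je^{-i\wt\vt},\qquad\text{that is,}\qquad \wt\vt=\vt-\tfrac i2\log J .
\]
In these variables $N_\inn$ satisfies \eqref{eq:hyp} on any strip in $\wt\vt$ and for $j$ in any disc of $\C$, if $\kappa$ is large. Proposition~\ref{prop:HJ}, with $\eta=0$, gives solutions $\wt S^\uu,\wt S^\st$ on $\DD^\uu,\DD^\st$.

Up to constants and an increase of $\kappa$, they are the only periodic solutions with gradient $\OO(|z|^{-4/3})$ on any strip. Indeed, such a solution $\wt S$ differs from $\GG(\wt S_z+\wt S_{\wt\vt})$ by a sum $\sum c_ke^{ik(\wt\vt-z)}$. Decay along horizontal rays forces $c_k=0$ for $k\neq0$. The uniqueness in Proposition~\ref{prop:HJ} then applies on a smaller strip.

The second item of that proposition gives $\wt S^\uu-\wt S^\st=\Upsilon\circ u$, where $\Upsilon'$ is bounded on a lower half plane and has zero mean. Thus
\[
\Upsilon'(u)=\Theta(j)e^{-iu}+\OO(e^{-2iu}),\qquad \Im u(-id,\wt\vt)=-d(1+o(1)),
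\]
with $\Theta$ holomorphic on the chosen disc. We have $\Theta(j)=0$ exactly when $\nabla(\wt S^\uu-\wt S^\st)=\OO(e^{-3d/2})$ at $z=-id$ on one, and then on every, circle $|X|=\text{const}$. By uniqueness, this condition does not depend on the choices of strip, disc, $\beta$ or $\kappa$. Let $\ZZ$ be the set of positive zeros.

Suppose that $j>0$ and that a pair of inner solutions satisfies \eqref{eq:toosmall}. On their graphs $J=j+\OO(|z|^{-4/3})$. So for large $|z|$ these are also graphs over $(z,\wt\vt)$ near $|X|=\sqrt j$, still $\OO(e^{-3d/2})$-close at $z=-id$. On each of them
\[
W\,dz-(J-j)\,d\wt\vt=dS+\tfrac i2(J-j)\,d\log J
\]
is exact. By uniqueness they are the graphs given by $\wt S^\uu$ and $\wt S^\st$, and so $j\in\ZZ$.

It remains to prove that $\Theta(0)\ne0$. This follows from the next two lemmas.

\subsection{The zero energy level}

\begin{lemma}\label{lem:convergent}
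If $\Theta(0)=0$, then \eqref{eq:hill} has a solution given, with $s=it$, by convergent series
\begin{equation}\label{eq:series}
x_2=c\,s^{2/3}\Big(1-\sum_{k\ge1}a_ks^{-2k}\Big),\qquad ix_1=\sum_{k\ge0}\xi_ks^{-1/3-2k},\qquad c=(27/2)^{1/3},
\end{equation}
and with $r/x_2\to1$ as $s\to\infty$.
\end{lemma}

\begin{proof}
For $j=0$ the graphs are $W=\wt S_z$, $Y=-i\partial_X\wt S$. The fixed point operator preserves the functions with only non-negative Fourier modes. So $\wt S^{\uu,\st}$ are holomorphic for $|X|\le1$. They define invariant surfaces $Y=Y^{\uu,\st}(z,X)=\OO(z^{-4/3})$ in the zero energy level. If $\Theta(0)=0$, the maximum principle gives $Y^\uu-Y^\st=\OO(e^{-3d/2})$ for $z=-id$ and $|X|\le1$.

Consider a region $|X|,|Y|\le C|z|^{-4/3}$. There $1/r-1/y_0=\OO(z^{-8/3})$ for $|W|\le c|z|^{-2/3}$. So the zero energy level is a graph $W=\mathcal W(z,X,Y)=\OO(z^{-8/3})$. On it, writing $N=N_\inn$,
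\begin{gather*}
N_W,N_{XX},N_{XY},N_{YY}=\OO(z^{-2}),\qquad N_X,N_Y=\OO(z^{-4/3}),\\
N_{WX},N_{WY}=\OO(z^{-2/3}),\qquad N_{WW}=\OO(z^{2/3}).
\end{gather*}
With $z$ as time, the equations are $X'=i\mathcal W_Y$, $Y'=-i\mathcal W_X$. Implicit differentiation gives
\begin{equation}\label{eq:reduced}
(X,Y)'=(iX,-iY)+\mathcal R(z,X,Y),\qquad \mathcal R(z,0,0)=\OO(z^{-4/3}),\quad D_{X,Y}\mathcal R=\OO(z^{-2}).
\end{equation}
On each surface we solve
\[
X(z)=\int_{z-i\infty}^ze^{i(z-z')}\,\mathcal R_1\big(z',X(z'),Y^{\uu,\st}(z',X(z'))\big)\,dz'
\]
by contraction. This gives solutions of \eqref{eq:reduced} of size $\OO(z^{-4/3})$ on $\DD^\uu$ and $\DD^\st$. Subtracting the two integral equations, their difference $\Delta$ is $\OO(e^{-3d/2})$ at $z=-id$. On the other hand, the difference of any two solutions of this size satisfies
\begin{equation}\label{eq:linear}
\Delta'=\big(\operatorname{diag}(i,-i)+\OO(z^{-2})\big)\Delta .
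\end{equation}
A non-zero solution of \eqref{eq:linear} cannot decay faster than $e^{-d}$. So $\Delta=0$, and we have one solution on $\DD^\uu\cup\DD^\st$. Near infinity this set contains a sector of opening larger than $\pi$.

Let $\varpi=e^{2\pi i/3}$. The map
\[
(z,W,X,Y)\mapsto(e^{i\pi}z,\varpi^2W,-\varpi Y,-\varpi X)
\]
multiplies \eqref{def:Nin} by $\varpi^2$ and the symplectic form by $-\varpi^2$. So it sends orbits to orbits and reverses time. It carries our solution near the negative real axis to a solution of the same size near the positive real axis. By \eqref{eq:linear}, a non-zero difference cannot tend to zero along the real axis. Hence our solution is symmetric.

It follows that the bounded functions $x_2/y_0$, $x_1/y_0'$ and $dt/dz=1/(1+N_W)$ are invariant under $z\mapsto e^{i\pi}z$. They are therefore holomorphic functions of $z^{-2}$ at infinity, and the first and third tend to $1$. We can take $t=z+\OO(1/z)$ odd in $z$, and \eqref{eq:series} follows.
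\end{proof}

The next lemma is a positivity argument, in the spirit of the one used by Suris \cite{Sur94} for standard-like maps.

\begin{lemma}\label{lem:divergent}
Every formal solution of \eqref{eq:hill} of the form \eqref{eq:series} diverges.
\end{lemma}

\begin{proof}
Put $\xi=ix_1$, $D=-d/ds$, $\upsilon=-Dx_2$ and
\[
U=\frac{x_2}{r^3}=x_2^{-2}\big(1-\xi^2/x_2^2\big)^{-3/2}=\sum_{k\ge0}U_ks^{-4/3-2k},\qquad U^*=\frac{\xi}{x_2}\,U .
\]
Equations \eqref{eq:hill} become $D^2\xi-2\upsilon+3\xi=U^*$ and $D\upsilon=2D\xi-U$. Define $G=D\xi-2U=\sum G_ks^{-4/3-2k}$. Then
\begin{equation}\label{eq:positive}
D\xi=2U+G,\qquad D\upsilon=3U+2G,\qquad G=D^2G+2D^2U-DU^* .
\end{equation}
We write $\preceq$ for the coefficientwise order. On series in negative powers of $s$, it is preserved by $D$.

We show by induction that $a_k\ge0$ and that $0\preceq\xi\preceq\upsilon$ up to index $k$. For $k=0$ this follows from \eqref{eq:positive}, since $G_0=0$. Assume it up to index $k-1$. Up to that index, $1/x_2$ and $U$ have non-negative coefficients, and
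\[
DU\succeq2\,\frac{\upsilon}{x_2}\,U\succeq2U^* .
\]
The last equation in \eqref{eq:positive} then gives, up to index $k$,
\begin{equation}\label{eq:growth}
G\succeq D^2G+\tfrac32D^2U\succeq0 .
\end{equation}
Now $U_k$ equals $2a_k/c^2$ plus a non-negative expression in the earlier coefficients. Since $6/c^3=4/9$, the second equation in \eqref{eq:positive} yields
\[
c\,\Big[\Big(2k-\frac23\Big)\Big(2k+\frac13\Big)-\frac49\Big]a_k\ge2G_k\ge0 .
\]
The bracket is positive, so $a_k\ge0$ and $U_k\ge0$. The first two equations in \eqref{eq:positive} give $0\preceq\xi\preceq\upsilon$ up to index $k$, which closes the induction.

By \eqref{eq:growth}, $G_1>0$ and $G_{k+1}\ge(2k+\frac43)(2k+\frac73)G_k$. So $G$ diverges, whereas it would converge if \eqref{eq:series} did.
\end{proof}

\section{The Poincar\'e map in the complex domain}\label{sec:return}

We now prove Theorem~\ref{thm:return}. Take a point of $\AAA$, let $E$ be the value of $V$ there, and use the coordinates of Section~\ref{sec:HJ}. The point has $\tau=T/2$ and $W=0$.

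\subsection{Exact coordinates}

Apply Proposition~\ref{prop:HJ} on $\DD$, with $j+\delta(E-2)$ in place of $j$ and with $|\eta|\le r_1\delta^2$. The solution $S(\tau,\vt,\eta)$ is real on the reals. At $\tau=T/2$ we have $S_\tau=\eta+\OO(\delta^2)$, with a constant independent of $r_1$. So we can fix $r_1$, and then $\kappa$, so that our point lies on the graph of some real $\eta_0$ with $|\eta_0|\le(r_1-2)\delta^2$.

\begin{lemma}\label{lem:eta}
We have $S_{\tau\eta}=1+\OO(d^{-2/3})$, $S_{\vt\eta}=\OO(d^{-2/3})$ and
\[
\delta^{5/2}S_{\eta\eta}=c(\delta^{3/2}\tau)+\OO(\delta),\qquad c(t)=-\int_{T_0/2}^t\partial_w^2Q_0(t',0)\,dt' .
\]
The functions $c$ and $c'$ are bounded, and $c(t+T_0)-c(t)=T_0'(E)$.
\end{lemma}

\begin{proof}
Differentiating the fixed point equation gives $\|g_\eta-1\|_{2/3}\le C$. With \eqref{eq:G}, this proves the first two estimates.

Along the solution, \eqref{eq:hyp} shows that $N_{WW}-Q_{WW}(\tau,0)$, $N_{WJ}$ and $N_{JJ}$ are bounded in $\|\cdot\|_0$, and that $Q_{WW}(\tau,0)=\OO(d^{2/3})$. A second differentiation gives first $\|g_{\eta\eta}\|_{-2/3}\le C$, and then $\|g_{\eta\eta}+Q_{WW}(\tau,0)\|_0\le C$. Applying $\GG$ over a length $\OO(\delta^{-3/2})$ proves the formula for $S_{\eta\eta}$.

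Finally, the period at energy $E+h$ is $\int_0^{T_0}(1+\partial_wQ_0)^{-1}dt$, evaluated at $w=h+\OO(h^2)$. Its derivative at $h=0$ is $c(T_0)-c(0)$.
\end{proof}

Parametrize the energy level by $(\tau,\vt,\eta)$ through the graphs of $S$, and put $\phi=S_\eta-\vt$. The symplectic form restricts to $d\phi\wedge d\eta$. Hence $\phi$ and $\eta$ are constant along orbits, and they are symplectic coordinates on the section $\tau=T/2$.

An orbit which leaves the section reaches the overlap of the chart with its translate by $T$, and then goes on to the section again. We read the change of chart at $\vt=0$. The Poincar\'e map $(\phi,\eta)\mapsto(\phi',\eta')$ is then given, with $\tau\in\DD'$, by
\begin{equation}\label{eq:implicit}
\phi=S_\eta(\tau+T,0,\eta),\qquad \phi'=S_\eta(\tau,0,\eta'),\qquad S_\tau(\tau,0,\eta')=S_\tau(\tau+T,0,\eta).
\end{equation}
It is exact, because a loop and its image bound a cylinder of orbits.

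\subsection{The kick}

Let $D(\tau,\vt,\eta)=S(\tau+T,\vt,\eta)-S(\tau,\vt,\eta)$. Put $\tau_1=i(A-\kappa-40)$ and let $\JJ$ be the segment from $-\tau_1$ to $\tau_1$. By Proposition~\ref{prop:HJ} on $\DD'$, we have $D=\Upsilon\circ u$, and we normalize $u(\tau_1,0,\eta)=0$. The function $\Upsilon'$ is bounded, has zero mean, and is defined on a strip of height $2A(1+o(1))$. So, for $\vt=0$, $\tau$ at bounded distance from the upper half of $\JJ$ and $\Im u\le-1$,
\begin{equation}\label{eq:fourier}
D_\tau=u_\tau\Big(\Theta_\mu(\eta)e^{-iu}+\OO\big(|e^{-iu}|^2+e^{-A/2}\big)\Big).
\end{equation}
Here $\Theta_\mu$ is holomorphic in $\eta$ and bounded.

\begin{lemma}
For small $\mu$, $|\Theta_\mu(\eta)|$ is bounded below by a positive constant.
\end{lemma}

\begin{proof}
Otherwise $\Theta_\mu(\eta)\to0$ along a sequence with $\mu\to0$ and with $j$ converging in $\KK$. By Montel's theorem we can assume that $S(iA+T+z,\vt,\eta)$ and $S(iA+z,\vt,\eta)$ converge, up to constants. Since $N\to N_\inn$, the limits form a pair of inner solutions. We can also assume that $u$ and $\Upsilon'$ converge. The limit of $\Upsilon'$ is $\OO(e^{-2iu})$, so the pair satisfies \eqref{eq:toosmall}. This contradicts Theorem~\ref{thm:stokes}.
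\end{proof}

We can now choose $\tau_*\in\JJ$ with $|\Theta_\mu(\eta_0)e^{-iu(\tau_*,0,\eta_0)}|=\delta^{5/2}$. It satisfies $d(\tau_*)\asymp|\log\delta|$. Thus the kick becomes comparable to the twist well before the singularity, and this is why $R$ can be arbitrarily large.

Put $\tau=\tau_*+\zeta$, $\eta=\eta_0+\delta^{5/2}p$ and $\eta'=\eta_0+\delta^{5/2}p'$, with $\zeta,p$ in any fixed bounded set. The functions $\Theta_\mu(\eta)$ and $u(\tau_*,0,\eta)$ are $\OO(|\log\delta|)$ on a disc of radius $\delta^2$ around $\eta_0$. By Cauchy's estimate they vary by $o(1)$ with $p$. Then \eqref{eq:implicit}, \eqref{eq:fourier} and Lemma~\ref{lem:eta} give
\begin{gather*}
p'=p+c_0e^{-i\zeta}+o(1),\\
\phi=a_0+\zeta+c_1p+o(1),\qquad \phi'=a_1+\zeta+(c_1-\Omega)p'+o(1).
\end{gather*}
Here $|c_0|=1$, $\Omega=T_0'(E)>0$, and $c_1=c(\delta^{3/2}\tau_*+T_0)$ is bounded. The constants $a_0,a_1$ are complex, and $\Im a_0\ge A/2$.

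Let $\alpha\in[-\pi,\pi]$ be congruent to $\Re(a_1-a_0)$ modulo $2\pi$, and set
\[
I=\alpha-\Omega p,\qquad \ph=\phi-(\Re c_1)p-a_2,\qquad b=-\frac{\Im c_1}{\Omega},\qquad K=2\Omega e^{b\alpha-\Im a_0}.
\]
The bound $B$ on $b$ depends only on $E_1,E_2$. Moreover $K\to0$, and our point has $I=\alpha$. For a suitable real $a_2$ and a suitable lift of the map, the formulas above become
\begin{equation}\label{eq:wall}
\begin{gathered}
I'-I=iw+o(1),\qquad \ph'-\ph-I=i\Im(a_1-a_0)+(i-b)w+o(1),\\
w=\tfrac12Ke^{-i\ph-bI}.
\end{gathered}
\end{equation}

\subsection{End of the proof of Theorem~\ref{thm:return}}

Let $\JJ_*$ be the segment from $-\tau_*$ to $\tau_*$. At bounded distance from $\JJ_*$ and for bounded $p$, we have $D_\tau=\OO(\delta^{5/2})$, by \eqref{eq:fourier} and conjugation. So the last equation in \eqref{eq:implicit} defines $\eta'$ holomorphically there.

Since $\partial_\tau\phi$ is close to $1$ and $\partial_p\phi$ is bounded, the first equation can be solved for $\tau$. This holds when $\phi$ is at bounded distance from the image of $\JJ_*$, whose endpoints have imaginary parts $\pm(\log(1/K)+\OO(1))$. The resulting map commutes with $\ph\mapsto\ph+2\pi$ at real points. Therefore it extends holomorphically to $Ke^{|\Im\ph|}\le2R$, $|I|\le2R$.

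Consider the errors
\[
e_1=I'-I-Ke^{-bI}\sin\ph,\qquad e_2=\ph'-\ph-I-Ke^{-bI}(\sin\ph-b\cos\ph).
\]
By \eqref{eq:wall} and conjugation, on the upper and lower boundary lines of the strip we have $e_1=o(1)$ and $e_2=\pm i\Im(a_1-a_0)+o(1)$. The means of $e_2$ on the two lines are equal, so $\Im(a_1-a_0)=o(1)$.

Hence the $k$-th Fourier coefficients of $e_1$ and $e_2$ are $o(1)(K/2R)^{|k|}$. On $Ke^{|\Im\ph|}<R$, both functions differ from their means by $o(1)Ke^{|\Im\ph|}$. We include the mean of $e_2$ in $\omega(I)$. Exactness gives $\int_0^{2\pi}f(1+g_\ph)\,d\ph=0$, so the mean of $e_1$ is $\OO(K^2)$. This proves \eqref{def:standard} for small $\mu$. \qed

\section{Absence of rational invariant curves}\label{sec:twist}

We prove Theorem~\ref{thm:twist}. As in Ushiki's theorem \cite{Ush80}, we complexify the invariant curve and contradict a maximum principle. Our map is not entire, so the main task is to show that the complex curve cannot leave the domain. We do this with complex versions of the comparison principle of Aubry--Mather theory.

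\subsection{A priori bounds for complex orbits}

For a complex orbit $(\ph_n,I_n)_{n\in\Z}$ of $\FF$ put
\[
x_n=\Im\ph_n,\qquad \rho_n=Ke^{x_n},\qquad \psi_n=\ph_n-ibI_n,\qquad \theta_n=\Re\psi_n .
\]
Given $M,P>1$ and $\gamma\in(0,1)$, we call the orbit \emph{admissible} if it is not real, $x_n\ge0$ for all $n$, the sequence $\theta_n-\nu n$ is bounded for some $|\nu|\le3\pi$, and
\begin{equation}\label{eq:admissible}
|\Re I_n|\le15,\qquad |\Im I_n|\le P,\qquad \rho_n\le M,\qquad |\theta_m-\theta_n|\le4\pi|m-n|+\gamma
\end{equation}
for all $n,m$. We take $R=2(M+P+15)$. Then admissible orbits stay, modulo $2\pi$, in a compact part of the domain.

\begin{proposition}\label{prop:apriori}
Given $B$, there are $M,P,\gamma,\eps_0$ such that, for $\eps\le\eps_0$, every admissible orbit has $x_n>0$ for all $n$ and satisfies \eqref{eq:admissible} with $14,P/2,M/2,\gamma/2$ in place of $15,P,M,\gamma$.
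\end{proposition}

\begin{proof}
We choose the constants in the order $M,P,\gamma,\eps_0$. Constants written $C$, $\OO$ or $\asymp$ depend only on $B$. Those written $\OO_M$ may also depend on $M$ and $P$, and $o(1)$ tends to zero with $\eps$. Put
\[
w_n=\tfrac12Ke^{-i\psi_n},\qquad \wt w_n=\tfrac12Ke^{i\ph_n-bI_n},\qquad\text{so that}\quad |w_n|\asymp\rho_n,\quad \wt w_n=\OO(K).
\]
By \eqref{def:standard}, $f$ and $g$ are $\OO(\rho_n)$ along the orbit, and
\begin{equation}\label{eq:orbit}
\begin{aligned}
I_{n+1}-I_n&=i(w_n-\wt w_n)+\OO(\eps\rho_n),\\
\psi_{n+1}-\psi_n&=\omega(I_{n+1})-2b\wt w_n+\OO(\eps\rho_n).
\end{aligned}
\end{equation}
In particular $|\Re I_{n+1}|\le4\pi+\gamma+o(1)\le14$, and
\begin{equation}\label{eq:modulus}
|w_{n+1}|=|w_n|\,e^{\Im I_{n+1}+o(1)},\qquad \Im(I_{n+1}-I_n)=\Re w_n+o(1).
\end{equation}
Since $\omega$ is real, $\Im\omega(I)=(1+\OO(\eps))\Im I$.

\medskip\noindent\emph{Step 1. There is $C_1=C_1(B)$ such that}
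\begin{equation}\label{eq:slope}
|\Im I_n|\le C_1(\sqrt{\rho_n}+\rho_n).
\end{equation}
Suppose that $\Im I_n=-s$ with $s>C_1(\sqrt{\rho_n}+\rho_n)$ and $C_1$ large. As long as $\Im I_k\le-s/2$ and $\rho_k\le\rho_n$, we have $x_{k+1}\le x_k-s/4$. During these steps $I$ changes by at most
\[
C\sum_k\rho_k\le C\rho_n(1+4/s)\le s/4 .
\]
So both inequalities hold for all $k\ge n$. Then $x_k\to-\infty$, which is excluded.

If $\Im I_n=s$ we argue backwards in time. The same estimates apply, because $\Im I_k>0$ implies $\rho_{k-1}\le C\rho_k$ by \eqref{eq:modulus}. This proves \eqref{eq:slope}. With $P=4C_1M$ we get $|\Im I_n|\le P/2$.

\medskip\noindent\emph{Step 2. If $M$ is large, then $\rho_n\le M/2$.}
By \eqref{eq:orbit}, $|\Im w_n|\le29$. So $\rho_n>M/2$ implies $|\Re w_n|\ge M/C$. If $\Re w_n>0$, then \eqref{eq:modulus} gives
\[
|w_{n+1}w_{n-1}|\ge|w_n|^2e^{M/C-1},
\]
which contradicts $\rho_{n\pm1}\le M$.

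If $\Re w_n<0$, then $\Im I_{n+1}\le-M/(3C)$ or $\Im I_n\ge M/(3C)$. In the first case $\rho_{n+1}$ is exponentially small in $M$, against \eqref{eq:slope} at $n+1$. In the second case $\rho_{n-1}$ is exponentially small and $\Im I_{n-1}\ge\Im I_n-1$, against \eqref{eq:slope} at $n-1$.

\medskip\noindent\emph{Step 3. We have $x_n>0$.}
The functions $f,g$ are real on the reals, and their derivatives are $\OO_M(K)$ where $\Im\ph=\OO_M(1)$. So there
\[
|\Im f|+|\Im g|=\OO_M(K)\,(|\Im\ph|+|\Im I|).
\]
Suppose that $x_n=0$. Then $x_{n-1}=\OO_M(1)$. Taking imaginary parts in the map, we obtain successively
\[
\Im I_{n-1}=-(1+o(1))x_{n-1},\quad \Im I_n=-(1+o(1))x_{n-1},\quad x_{n+1}=-(1+o(1))x_{n-1}.
\]
As $x_{n\pm1}\ge0$, all these numbers vanish. Repeating the argument shows that the orbit is real, which is excluded.

\medskip\noindent\emph{Step 4. Where the last bound can fail.}
Suppose that the last inequality in \eqref{eq:admissible} fails with $\gamma/2$. Then, for a sign $\varsigma$ and $I_*=-4\pi\varsigma$, the sequence $h_k=\varsigma(\theta_k-I_*k)$ drops by more than $\gamma/2$ between two indices. It never drops by more than $\gamma$, and it tends to $\pm\infty$ as $k\to\pm\infty$. So it has a local maximum at some $n$ and a local minimum at some $m>n$, with
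\[
\gamma/2<h_n-h_m\le\gamma .
\]

Let $k\in\{n,m\}$ and let $\Delta^2$ denote the second difference. At a local extremum, $|h_{k\pm1}-h_k|\le|\Delta^2\theta_k|$. Since $\rho_{k-1}=\OO_M(\rho_k)$, \eqref{eq:orbit} gives
\[
\Delta^2\psi_k=i(w_k-\wt w_k)-2b(\wt w_k-\wt w_{k-1})+\OO_M(\eps\rho_k).
\]
In particular $h_k-h_{k-1}=\OO_M(\rho_k)$. With \eqref{eq:slope}, this shows that $\ph_k-\ph_{k-1}-I_*$ and $I_k-I_{k-1}$ are $\OO_M(\sqrt{\rho_k})$. Hence $\wt w_k-\wt w_{k-1}$ and $\wt w_k-|\wt w_k|e^{i\theta_k}$ are $\OO_M(K\sqrt{\rho_k})$. As $K\sqrt{\rho_k}\le\sqrt K\rho_k\le\eps\rho_k$, we obtain
\begin{equation}\label{eq:second}
\Delta^2\theta_k=(|w_k|+|\wt w_k|)\sin\theta_k+\OO_M(\eps\rho_k).
\end{equation}

Thus $\sin h_n\le\OO_M(\eps)$ and $\sin h_m\ge-\OO_M(\eps)$. If $\gamma$ is small and $\eps\ll\gamma$, both $h_n$ and $h_m$ are within $3\gamma$ of a multiple of $\pi$. The multiple is odd, since otherwise $\sin h_n-\sin h_m\ge\gamma/4$. Then \eqref{eq:second} gives $h_n-h_{n-1}=\OO_M(\gamma\rho_n)$.

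Relabel so that $n=0$, and put $\pi_k=\omega(I_k)-I_*$ and $r=\sqrt{\rho_0}$, where $\rho_0=Ke^{x_0}$. By \eqref{eq:orbit} and \eqref{eq:slope},
\begin{equation}\label{eq:initial}
e^{i\theta_0}=-1+\OO(\gamma),\qquad \Re\pi_0=\OO_M((\gamma+\eps)r),\qquad \Im\pi_0=\OO_M(r).
\end{equation}

\medskip\noindent\emph{Step 5. For small $\gamma$ and $\eps$, \eqref{eq:initial} is impossible.}
Otherwise there is a sequence of maps and orbits satisfying \eqref{eq:initial} with $\gamma,\eps\to0$. Along a subsequence, one of three cases holds.

(a) The number $r$ is bounded below. By \eqref{eq:orbit}, the orbits converge to a solution of
\[
\pi_{k+1}=\pi_k+iw_k,\qquad w_{k+1}=w_ke^{-i\pi_{k+1}},
\]
with $w_0<0$ and $\pi_0$ purely imaginary. Then all $w_k$ are negative and $\Im\pi_k$ is strictly decreasing. So $\Im\pi_1<0$ or $\Im\pi_0>0$. In one time direction $w_k\to0$ while $\Im\pi_k$ stays away from zero. This contradicts \eqref{eq:slope}, which passes to the limit.

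(b) We have $r\to0$ and $x_0\to\infty$, so that $K/r^2\to0$. In the time $rk$, the pair $(\pi_k/r,w_k/r^2)$ converges on bounded intervals to a solution $(i\mathsf s,\mathsf w)$ of
\[
\dot{\mathsf s}=\mathsf w,\qquad \dot{\mathsf w}=\mathsf s\mathsf w,
\]
with $\mathsf s$ real and $\mathsf w<0$. The same argument contradicts \eqref{eq:slope}.

(c) The number $x_0$ is bounded. Let $K_*=Ke^{-bI_*}$. In the time $\sqrt{K_*}\,k$, the sequence $\ph_k-I_*k$ converges modulo $2\pi$ to a solution $\pi+ix(t)$ of $\ddot\ph=\sin\ph$, with $x$ real. So $\ddot x=-\sinh x$. Since $x\ge0$ for all time, $x\equiv0$.

Hence, on bounded time intervals, the orbit tends to the real point $(\pi,I_*)$. Taking imaginary parts in the map, as in Step 3, we get
\begin{align*}
x_{k+1}-x_k&=(1+o(1))\Im I_k+\OO_M(K)\,x_k,\\
\Im(I_{k+1}-I_k)&=-(1+o(1))K_*x_k+\OO_M(K)\Im I_k .
\end{align*}
Divide $(x_k,\Im I_k/\sqrt{K_*})$ by its norm at $k=0$, which is not zero. In the limit we obtain a non-zero solution of $\ddot x=-x$ which is never negative. This is absurd.
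\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:twist}}

Let $\Gamma\subset\{|I|\le2\pi\}$ be an invariant curve on which the mean increment of $\ph$ is $\nu=2\pi m/\ell$. Then $|\nu|\le3\pi$. Put $G=\FF^\ell-(2\pi m,0)$.

By Birkhoff's theorem \cite{KH95}, $\Gamma$ is a Lipschitz graph. On it $\FF$ is an increasing bi-Lipschitz map of $\ph$. The twist tilts the upward vertical to the right, and $\Gamma$ prevents its iterates from reaching the downward vertical. So $\partial\ph_\ell/\partial I_0>0$ on $\Gamma$. The orbits of $\Gamma$ satisfy the improved bounds of Proposition~\ref{prop:apriori}.

\medskip\noindent\emph{Curves of periodic points.}
Suppose that $G$ is the identity on $\Gamma$. By the implicit function theorem, $\Gamma$ is analytic. The points of its complexification with small $\Im\ph_0>0$ are fixed by $G$ and have admissible orbits.

By Proposition~\ref{prop:apriori}, the fixed points of $G$ with admissible orbit form an open subset of the analytic set of all its fixed points. Let $\mathcal X$ be an irreducible component of this subset which contains the points above. Modulo $2\pi$, the closure of $\mathcal X$ is compact, and it adds only real points to $\mathcal X$. So the positive pluriharmonic function $\Im\ph_0$ attains its maximum on $\mathcal X$. It is then constant, which is false near $\Gamma$.

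\medskip\noindent\emph{Unsplit separatrices.}
Otherwise $\Gamma$ contains an arc whose points tend to fixed points $z^-$ and $z^+$ of $G$ in the past and in the future. The change $(\ph,I)\mapsto(-\ph,-I)$ only replaces $b$ by $-b$. So we can assume that $G$ increases $\ph$ on the arc. The fixed points may be degenerate, and the next lemma, proved in Appendix~\ref{app:ends}, covers that case too.

\begin{lemma}\label{lem:ends}
There are $l^\pm\in(0,\infty]$ and holomorphic maps $\Phi^\pm$ into $\C^2$, with $G\circ\Phi^\pm(t)=\Phi^\pm(t+1)$, which have the following properties. They parametrize the ends of the arc for real $t$, and they are real on $\Im t=l^\pm$ if $l^\pm<\infty$. For every compact $\mathcal C\subset\{0\le\Im t\le l^\pm\}$ and all large integers $n$:
\begin{enumerate}
\item The map $t\mapsto\Phi^\pm(t\pm n)$ is an injective immersion near $\mathcal C$. It tends uniformly to $z^\pm$ as $n\to\infty$.
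\item If $t\in\mathcal C$ and $0<\Im t<l^\pm$, the points $\FF^k\Phi^\pm(t\pm n)$, $0\le k<\ell$, have $\Im\ph>0$.
\end{enumerate}
\end{lemma}

Let $\mathbb S^\pm=\{0<\Im t<l^\pm\}$. For $t$ in the closure of $\mathbb S^-$, consider the orbit through $G^n\Phi^-(t-n)$, as long as it is defined. Let $\mathbb O\subset\mathbb S^-$ be the open set of points near which this orbit is admissible and its $n$-th iterate by $G$ equals $\Phi^+(t^+(t)+n)$ for large $n$. Here $t^+$ is required to be holomorphic with values in $\mathbb S^+$. By injectivity, $t^+$ is well defined on $\mathbb O$.

The set $\mathbb O$ is not empty. Indeed, at a real $t$ the function $t^+$ and each $\ph_k$ are real with positive derivative. So a small positive $\Im t$ gives $x_k>0$ for any finite number of indices $k$, and Lemma~\ref{lem:ends} handles the two tails.

We claim that $t^+\to\infty$ at every boundary point $t_*\in\mathbb S^-$ of $\mathbb O$. Suppose instead that $t_i\to t_*$ with $t_i\in\mathbb O$ and $t^+(t_i)\to t^+_*$. By continuity, the orbit of $t_*$ exists for all time, satisfies \eqref{eq:admissible}, and ends along $\Phi^+(t_*^++n)$. It is not real, because of its backward tail. So it is admissible and $t_*^+\in\mathbb S^+$.

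Fix a large $n$. The curve of $n$-th iterates meets the embedded disc $\Phi^+$ near $t^+_*+n$ at the parameters $t_i$, which accumulate at $t_*$. So it lies in that disc for all $t$ near $t_*$. The orbits of these $t$ are uniformly close to the orbit of $t_*$. By Proposition~\ref{prop:apriori} and the second item of Lemma~\ref{lem:ends}, they are admissible. Thus $t_*\in\mathbb O$, a contradiction which proves the claim.

The function $1/(t^++i)$, extended by zero outside $\mathbb O$, is therefore continuous on $\mathbb S^-$ and holomorphic where it is not zero. By Rad\'o's theorem it is holomorphic, so $\mathbb O$ is dense in $\mathbb S^-$. Hence the orbit of every $t$ in the closed strip exists and satisfies \eqref{eq:admissible}.

Now $x_0(t)$ is a bounded harmonic function on $\mathbb S^-$. It is continuous up to the boundary and vanishes there, so it vanishes identically. But it is positive on $\mathbb O$. This contradiction proves Theorem~\ref{thm:twist}. \qed

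\appendix
\section{The ends of a separatrix}\label{app:ends}

We prove Lemma~\ref{lem:ends} for $z^+$. For $z^-$ one uses $G^{-1}$. The matrix $DG(z^+)$ preserves the interval of limit directions of the chords from $z^+$ to the arc. So it has a positive eigenvalue, and its determinant is $1$.

\paragraph{The hyperbolic case.}
Let the eigenvalues be $e^{\pm\chi}$ with $\chi>0$. Let $\Psi$ be the real-analytic linearizing parametrization of the local stable manifold, positive on the arc. Take $\Phi^+(t)=\Psi(e^{-\chi t})$ and $l^+=\pi/\chi$. Since $\FF$ is increasing and bi-Lipschitz on $\Gamma$, the $\ph$-component of each $\FF^k\circ\Psi$ has negative derivative at $0$. The lemma follows.

\paragraph{The parabolic case.}
Let both eigenvalues be $1$. As $\partial\ph_\ell/\partial I_0\neq0$, we can use the coordinates $x=\ph(z^+)-\ph$ and $h=x-x\circ G$. Then
\[
G(x,h)=(x-h,\ h+a(x,h)),
\]
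where $a$ has no constant or linear part. The Jacobian $1+a_x+a_h$ is the quotient of the values of the area density at $(x,h)$ and at $G(x,h)$. Hence $a_h(x,0)=-a_x(x,0)+\OO(a(x,0))$.

An orbit on the arc has $x_n,h_n>0$ and $\sum_{i\ge n}h_i=x_n\to0$. If $a(x,0)\equiv0$, then $h_{n+1}=h_n(1+\OO(h_n))$, and $h_n$ could not tend to zero. So, for some $k\ge2$ and $c\neq0$,
\[
a=-cx^k+\OO(x^{k+1}+x^{k-1}h+h^2).
\]
For large $n$ this gives $h_{n+1}=h_n(1+\OO(h_n))-c_nx_n^k$ with $c_n/c\in[1/2,2]$. Therefore $c>0$ and $h_n\asymp\sum_{i\ge n}x_i^k$. Squaring,
\[
h_n^2\asymp\sum_{i\ge n}x_i^k\sum_{i'\ge i}x_{i'}^k\asymp\sum_{i\ge n}x_i^kh_i\asymp x_n^{k+1}.
\]

Put $x=\zeta^2$ and $h=\zeta^{k+1}u$. The map becomes holomorphic in $(\zeta,u)$ near $\zeta=0$, with
\[
\zeta'=\zeta-\tfrac12u\zeta^k+\OO(\zeta^{k+1}),\qquad u'=u+\zeta^{k-1}\big(\tfrac{k+1}2u^2-c\big)+\OO(\zeta^k).
\]
Along the orbit $u_n\asymp1$ and $\sum\zeta_n^{k-1}=\infty$. The value $u_*=\sqrt{2c/(k+1)}$ is repelling, so $u_n$ can stay between positive constants only if $u_n\to u_*$.

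In the variables $(\zeta,v)$, with $v=u-u_*$, the map is tangent to the identity of order $k$. Its leading part is
\[
\big(-\tfrac12u_*\zeta^k,\ (k+1)u_*\zeta^{k-1}v+c'\zeta^k\big).
\]
This has a non-degenerate characteristic direction transverse to $\zeta=0$. The theorem of \'Ecalle and Hakim \cite{Hak98,AR14} then gives an invariant holomorphic graph $v=\psi(\zeta)=\OO(\zeta)$ over an attracting petal around the positive $\zeta$-axis.

Along an orbit of the arc, $\Delta_n=v_n-\psi(\zeta_n)$ tends to zero and satisfies
\[
\Delta_{n+1}=\Delta_n\big(1+((k+1)u_*+o(1))\zeta_n^{k-1}\big).
\]
So $\Delta_n=0$. The end of the arc thus lies on the graph, which is therefore real.

On the graph the dynamics is $\zeta\mapsto\zeta-\frac12u_*\zeta^k+\OO(\zeta^{k+1})$. It has a univalent Fatou coordinate $t$, real on the real axis, with $dt/d\zeta\sim-2/(u_*\zeta^k)$. Let $\Phi^+$ be the corresponding parametrization, and take $l^+=\infty$.

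For bounded $\Im t$ and $\Re t\to\infty$, the argument of $d\ph/dt$ tends to zero and $dh/d\ph\to0$. So the direction of $d\Phi^+/dt$ tends to the real tangent of the arc at $z^+$, pointing to the right. The images of this vector under the derivatives of the iterates of $\FF$ also point to the right. Hence the $\ph$-components of $\FF^i\circ\Phi^+$, $0\le i<\ell$, have derivatives with positive real part. Integrating vertically from the real axis proves the second item of the lemma. \qed

\begin{thebibliography}{BCGG25}
\small

\bibitem[AMS23]{AMS23} M.-C. Arnaud, J. E. Massetti and A. Sorrentino. On the fragility of periodic tori for families of symplectic twist maps. \emph{Adv. Math.} 429, 2023.

\bibitem[Ang90]{Ang90} S. B. Angenent. Monotone recurrence relations, their Birkhoff orbits and topological entropy. \emph{Ergodic Theory Dynam. Systems} 10, 1990.

\bibitem[AR14]{AR14} M. Arizzi and J. Raissy. On \'Ecalle--Hakim's theorems in holomorphic dynamics. In \emph{Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014.

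\bibitem[Bal06]{Bal06} I. Baldom\'a. The inner equation for one and a half degrees of freedom rapidly forced Hamiltonian systems. \emph{Nonlinearity} 19, 2006.

\bibitem[BCGG25]{BCGG25} I. Baldom\'a, M. J. Capi\'nski, M. Giralt and M. Guardia. Breakdown of homoclinic orbits to $L_3$: Nonvanishing of the Stokes constant. \emph{Discrete Contin. Dyn. Syst.} 45, 2025. arXiv:2312.13138.

\bibitem[BGG22]{BGG22} I. Baldom\'a, M. Giralt and M. Guardia. Breakdown of homoclinic orbits to $L_3$ in the RPC3BP (I). \emph{Adv. Math.} 408, 2022.

\bibitem[BGG23a]{BGG23} I. Baldom\'a, M. Giralt and M. Guardia. Breakdown of homoclinic orbits to $L_3$ in the RPC3BP (II). \emph{Adv. Math.} 430, 2023.

\bibitem[BGG23b]{BGG23b} I. Baldom\'a, M. Giralt and M. Guardia. Coorbital homoclinic and chaotic dynamics in the Restricted 3-Body Problem. arXiv:2312.13819.

\bibitem[Boy88]{Boy88} P. Boyland. Rotation sets and Morse decompositions in twist maps. \emph{Ergodic Theory Dynam. Systems} 8$^*$, 1988.

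\bibitem[Chi79]{Chi79} B. V. Chirikov. A universal instability of many-dimensional oscillator systems. \emph{Phys. Rep.} 52, 1979.

\bibitem[Chi87]{Chi87} C. Chicone. The monotonicity of the period function for planar Hamiltonian vector fields. \emph{J. Differential Equations} 69, 1987.

\bibitem[FS24]{FS24} C. Fierobe and A. Sorrentino. On the existence of periodic invariant curves for analytic families of twist maps and billiards. arXiv:2407.17090.

\bibitem[Gel99]{Gel99} V. G. Gelfreich. A proof of the exponentially small transversality of the separatrices for the standard map. \emph{Comm. Math. Phys.} 201, 1999.

\bibitem[GMS16]{GMS16} M. Guardia, P. Mart\'in and T. M. Seara. Oscillatory motions for the restricted planar circular three body problem. \emph{Invent. Math.} 203, 2016.

\bibitem[Hak98]{Hak98} M. Hakim. Analytic transformations of $(\C^p,0)$ tangent to the identity. \emph{Duke Math. J.} 92, 1998.

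\bibitem[HP86]{HP86} M. H\'enon and J.-M. Petit. Series expansions for encounter-type solutions of Hill's problem. \emph{Celestial Mech.} 38, 1986.

\bibitem[Kat80]{Kat80} A. Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51, 1980.

\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems}. Cambridge Univ. Press, 1995.

\bibitem[Laz84]{Laz84} V. F. Lazutkin. Splitting of separatrices for the Chirikov standard map. VINITI preprint, 1984. English translation in \emph{J. Math. Sci.} 128, 2005.

\bibitem[Mos73]{Mos73} J. Moser. \emph{Stable and Random Motions in Dynamical Systems}. Princeton Univ. Press, 1973.

\bibitem[Poi92]{Poi92} H. Poincar\'e. \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}. Gauthier-Villars, 1892--1899.

\bibitem[Sau01]{Sau01} D. Sauzin. A new method for measuring the splitting of invariant manifolds. \emph{Ann. Sci. \'Ecole Norm. Sup.} 34, 2001.

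\bibitem[Sur94]{Sur94} Yu. B. Suris. On the complex separatrices of some standard-like maps. \emph{Nonlinearity} 7, 1994.

\bibitem[Ush80]{Ush80} S. Ushiki. Sur les liaisons-cols des syst\`emes dynamiques analytiques. \emph{C. R. Acad. Sci. Paris} 291, 1980.

\bibitem[VT91]{VT91} J. J. P. Veerman and F. M. Tangerman. Intersection properties of invariant manifolds in certain twist maps. \emph{Comm. Math. Phys.} 139, 1991.

\bibitem[Xia92]{Xia92} Z. Xia. Melnikov method and transversal homoclinic points in the restricted three-body problem. \emph{J. Differential Equations} 96, 1992.

\bibitem[Yag24]{Yag24} K. Yagasaki. Non-integrability of the restricted three-body problem. \emph{Ergodic Theory Dynam. Systems} 44, 2024.

\bibitem[Zeh73]{Zeh73} E. Zehnder. Homoclinic points near elliptic fixed points. \emph{Comm. Pure Appl. Math.} 26, 1973.

\end{thebibliography}

\end{document}
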